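\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shN}{\mathscr{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\lra}{\longrightarrow}

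\title[Degenerations of Fano varieties]{Torsion in Picard schemes, null-homotopic curves, and degenerations of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a normal projective variety in characteristic $p>0$ that is a degeneration of a separably rationally connected variety. We show that $\Pic^\tau_{Y/k}$ vanishes, that all torsors under finite group schemes are trivial, and that Kodaira vanishing holds in degree one. If $Y$ is smooth, then $H^2(Y,\O_Y)$ vanishes as well. There is no condition on the prime, the dimension or the ramification of the base. In particular, a smooth Fano variety with torsion in its Picard scheme has no lifting to characteristic zero. The proofs rest on deforming curves of higher genus to constant maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

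When a projective variety is reduced modulo a prime $p$, its Picard scheme may acquire torsion that has no counterpart in characteristic zero. This torsion lives in the group scheme $\Pic^\tau$ of numerically trivial invertible sheaves, whose Lie algebra is $H^1(\O)$. For smooth proper schemes over a discrete valuation ring of mixed characteristic with ramification index $e<p-1$, Raynaud \cite{Ray} proved that $\Pic^\tau$ is flat, so nothing new appears. He also showed that flatness fails in general. For $p=2$ his condition is never satisfied, and Bhatt, Morrow and Scholze \cite{BMS} found a smooth projective scheme over $\ZZ_2$ where $H^2_{\rm crys}$ of the closed fiber has torsion, although the $2$-adic cohomology of the geometric generic fiber has none.

Our concern is this phenomenon for \emph{Fano varieties}, and more generally for rationally connected varieties. Smooth Fano varieties in characteristic zero have $\Pic^\tau=0$. Fanelli and Schr\"oer \cite{FS} asked how much of this survives in characteristic $p$, or in the presence of singularities. They introduced the maximal finite unipotent quotient $\Upsilon_{Y/k}$ of $\Pic^\tau_{Y/k}$, and constructed non-normal Fano threefolds in characteristic two where it equals $\ZZ/2\ZZ$ or $\alpha_2$. Smooth Fano threefolds have no such torsion, by Shepherd-Barron \cite{SB}. However, Waldron and Witaszek \cite{WW} recently found a smooth Fano fourfold in characteristic two with $H^1(Y,\O_Y)\neq0$. So torsion does occur, and one would like to know whether it can occur on the reduction of a complex Fano variety.

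If $Y$ is smooth and \emph{separably rationally connected}, then $\Pic^\tau_{Y/k}=0$, by work of Biswas and dos Santos \cite{BdS} and Gounelas \cite{Gou}. Their arguments need very free rational curves on $Y$ itself, and these may disappear under specialization: Koll\'ar \cite{Kol95} found normal reductions of smooth Fano varieties that are not even separably uniruled. A decomposition of the diagonal with rational coefficients does specialize in smooth families. It gives Esnault's vanishing for Witt vector cohomology \cite{Esn} and the constancy of the Picard number \cite{GJ}, but it does not control torsion.

We prove that torsion never arises in this way. Let $k$ be an algebraically closed field of characteristic $p>0$. A projective $k$-scheme $Y$ is called a \emph{degeneration of a separably rationally connected variety} if it is the closed fiber of a flat projective scheme over a discrete valuation ring $R$, whose geometric generic fiber is integral and receives a birational morphism from a smooth projective separably rationally connected variety. The ring $R$ may have equal or mixed characteristic and may be arbitrarily ramified. Every reduction of a klt Fano variety from characteristic zero is an example.

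\begin{maintheorem}
{\rm (see Thm.\ \ref{flat bundles}, Cor.\ \ref{no torsion} and Thm.\ \ref{differentials})}
Let $Y$ be a normal degeneration of a separably rationally connected variety. Then every numerically flat vector bundle on $Y$ is trivial. Consequently $\Pic^\tau_{Y/k}=0$, and every torsor over $Y$ under a finite group scheme is trivial. If $\dim(Y)\geq2$, then $H^1(Y,\shL^{\otimes-1})=0$ for all ample invertible sheaves $\shL$.
\end{maintheorem}

The other cohomology group that governs the Picard scheme is $H^2(Y,\O_Y)$, which contains the obstructions to deforming invertible sheaves. It vanishes too:

\begin{maintheorem}
{\rm (see Thm.\ \ref{second cohomology})}
Let $Y$ be a degeneration of a separably rationally connected variety. If $Y$ is smooth, or merely satisfies Serre's conditions $(R_2)$ and $(S_3)$, then $H^2(Y,\O_Y)=0$.
\end{maintheorem}

It follows that the geometric Picard group does not change under smooth degeneration (Theorem \ref{picard constant}). For Fano varieties we obtain:

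\begin{maintheorem}
{\rm (see Thm.\ \ref{fano})}
Let $Y$ be a smooth Fano variety that lifts to some discrete valuation ring of characteristic zero. Then $\Pic^\tau_{Y/k}$, $\Upsilon_{Y/k}$, $H^0(Y,\Omega^1_Y)$ and $H^2(Y,\O_Y)$ all vanish. If $\dim(Y)\leq5$, then $H^i(Y,\O_Y)=0$ for every $i>0$.
\end{maintheorem}

The idea is to replace separable rational connectedness by a weaker property that does specialize. Fix a smooth curve $C$ of genus $g\geq2$. We call a morphism $C\to X$ \emph{null-homotopic} if it can be moved to a constant map, where the source stays fixed but rational curves may split off or be absorbed along the way. On a separably rationally connected variety every such morphism is null-homotopic (Theorem \ref{null-homotopic}). By Zariski's Connectedness Theorem, this passes to the complete intersection curves on a degeneration $Y$, and these curves see all invariants in the first theorem. To detect $H^2(Y,\O_Y)$ we use a Lefschetz pencil of curves. We show that a non-zero class survives every finite base change of the pencil, whereas a null-homotopy of the geometric generic member forces it to die after one.

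Several ingredients come from earlier work. The technique of combs is due to Koll\'ar, Miyaoka and Mori, and we use it in the form given by Graber, Harris and Starr \cite{GHS} and de Jong and Starr \cite{dJS}. Breaking a curve into rational curves by varying its moduli appears in Tian and Zong \cite{TZ}. Lifting equivalences from a closed fiber after attaching teeth goes back to Koll\'ar \cite{Kol04}, see also Koll\'ar and Tian \cite{KT}. Our homotopy classes are the components of the spaces of rational maps considered by Gaitsgory \cite{Gai}. Killing coherent cohomology by finite covers is a method of Hochster and Huneke \cite{HH} and Bhatt \cite{Bha}, of which we need only the case of curves. Theorem \ref{null-homotopic} is close in spirit to the recent results on one-cycles and zero-cycles by Hu and Wu \cite{HW}, Tian and Xu \cite{TX} and Wu \cite{Wu}. For us it is a tool, and we give a proof in all characteristics that does not depend on these papers.

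Two questions are left open. We do not know whether $H^i(Y,\O_Y)$ vanishes for $i\geq3$ on all smooth degenerations. Furthermore, our arguments need normality, so they do not apply to the threefolds of \cite{FS}.

\medskip
Here is the plan of the paper. Section \ref{Homotopies} introduces homotopies and shows that they specialize. Section \ref{Combs} collects what we need about combs, and Section \ref{Curves} proves that curves on separably rationally connected varieties are null-homotopic. Section \ref{Torsion} treats torsion on normal degenerations, and Section \ref{Second} the second cohomology group. The applications to Picard groups and Fano varieties are in Section \ref{Fano}.

\section{Homotopies of curves}
\label{Homotopies}

Let $k$ be an algebraically closed field of any characteristic, $X$ a projective $k$-scheme, and $C$ a smooth connected projective curve. A \emph{family of morphisms} $C\to X$ is a rational map $\varphi\colon C\times T\dashrightarrow X$, where $T$ is a smooth connected curve. It is defined outside a finite set, so each $t\in T(k)$ gives a morphism $\varphi_t\colon C\to X$. We may always replace $T$ by its smooth compactification.

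\emph{Homotopy} is the equivalence relation on morphisms $C\to X$ generated by $\varphi_{t_0}\sim\varphi_{t_1}$. A morphism is \emph{null-homotopic} if it is homotopic to a constant one. Homotopies are preserved under composition with a morphism $X\to X'$, and constant maps into the same connected component of $X$ are homotopic.

Homotopy classes can be described by projective schemes. Let $R$ be a noetherian ring, $\cC$ a smooth projective $R$-curve with geometrically connected fibers of genus $g$, and $\cX\subset\PP^N_R$ a closed subscheme. Fix an invertible sheaf $\shL$ on $\cC$ of fiber degree $>2g$. For $d\geq1$ the module $H^0(\cC,\shL^{\otimes d})$ is locally free and commutes with base change. Let $Q_d$ be the projective $R$-scheme of non-zero tuples
$$
(s_0:\ldots:s_N),\qquad s_i\in H^0(\cC,\shL^{\otimes d}),
$$
that satisfy the homogeneous equations of $\cX$. The $s_i$ may have common zeros. A geometric point of $Q_d$ defines a rational map, hence a morphism $f$, from the fiber of $\cC$ to that of $\cX$. The points defining a given $f$ form the projective space $P_d(f)$ of lines in $H^0(\shL^{\otimes d}\otimes f^*\O(-1))$.

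\begin{lemma}
\label{quasi-maps}
Suppose $R=k$. Two morphisms $f,f'\colon C\to X$ are homotopic if and only if, for some $d$, the spaces $P_d(f)$ and $P_d(f')$ are non-empty and lie in the same connected component of $Q_d$.
\end{lemma}

\begin{proof}
Two points in a connected component of $Q_d$ are joined by a chain of images of smooth connected curves. A morphism $T\to Q_d$ gives a tuple of sections of an invertible sheaf on $C\times T$ that vanishes identically on no $C\times\{t\}$. This is a family of morphisms, so the condition is sufficient.

Multiplication by a non-zero section of $\shL$ is a morphism $Q_d\to Q_{d+1}$ that sends $P_d(f)$ into $P_{d+1}(f)$. Hence the condition persists as $d$ grows, and defines an equivalence relation. A family $\varphi$ with parameter curve $T$ is given by a $k(T)$-valued point of some $Q_d$. This point extends to a morphism $T\to Q_d$, which sends $t$ into $P_d(\varphi_t)$. So the condition is necessary.
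\end{proof}

In particular, being homotopic or null-homotopic is unaffected by passing to a larger algebraically closed field.

\begin{proposition}
\label{specialization}
Suppose $R$ is a discrete valuation ring. Let $f\colon\cC\dashrightarrow\cX$ be an $R$-morphism defined on an open set that meets the closed fiber. If $f$ is null-homotopic on the geometric generic fiber, then it is null-homotopic on the geometric closed fiber.
\end{proposition}

\begin{proof}
We may replace the fraction field $K$ by a finite extension, and $R$ by a discrete valuation ring in it that dominates $R$. By Lemma \ref{quasi-maps}, we can then find a geometrically connected and geometrically reduced closed subscheme $Z\subset Q_d\otimes K$ with two rational points, which define $f_K$ and a constant map. The closure $\bar Z\subset Q_d$ is flat and proper, and $H^0(\bar Z,\O)=R$. So its closed fiber is geometrically connected, by Zariski's Connectedness Theorem. The two points extend to sections of $\bar Z$. Each section defines a morphism on an open set of $\cC$ that meets the closed fiber, so their reductions define the reduction of $f$ and a constant map. Now apply Lemma \ref{quasi-maps} again.
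\end{proof}

\section{Combs}
\label{Combs}

In this section $X$ is a smooth projective separably rationally connected variety of dimension at least three, over an algebraically closed field $k$. A morphism $b\colon\PP^1\to X$, possibly constant, is \emph{free} if $b^*T_X$ is globally generated, and \emph{very free} if $b^*T_X$ is ample. Over each algebraically closed extension of $k$, every finite set of points lies on an embedded very free curve \cite[Theorem IV.3.9]{Kol96}.

Let $\cM_{g,m}$ be the stack of triples $(D,q,h)$, where $D$ is a connected projective nodal curve of arithmetic genus $g$, $q=(q_1,\ldots,q_m)$ are distinct smooth points, and $h\colon D\to X$ is a morphism. We call such a triple a \emph{map}, denote it by $h$, and also write $q$ for the divisor $\sum q_j$. No stability condition is imposed. The stack $\cM_{g,m}$ is algebraic and locally of finite type.

The stacks of stable maps of given degree to a projective scheme are proper \cite{AO}, and hence receive surjections from projective schemes \cite{Ols}. Every map becomes stable after adding marked points. So if $V\supset k$ is a valuation ring with algebraically closed fraction field, each map over this field extends over $V$.

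Let $h$ be a map over an algebraically closed field, $z\in D$ a smooth unmarked point, and $b$ a free curve with $b(0)=h(z)$. Gluing $0$ to $z$ gives a map $h+b$, and we call $b$ a \emph{tooth}. For a finite set $A$ of teeth at distinct points we write $h+A$. Evaluation at $0$ is a smooth morphism from the scheme of free curves to $X$. Therefore \emph{teeth extend in families}: if $h$ is a fiber of a family of maps, a tooth on $h$ extends over an \'etale neighborhood in the base, and over the whole base if this is henselian local with closed fiber $h$.

We shall work with three morphisms $\Phi\colon\cM\to Z$.
\begin{enumerate}
\item[(a)] $\cM=\cM_{g,0}$ with $g\geq2$, and $Z=\Spec(k)$.
\item[(b)] $\cM=\cM_{0,m}$ with $m\geq1$, and $\Phi$ is the evaluation to $Z=X^m$.
\item[(c)] $\cM=\cM_g^{\rm rt}\subset\cM_{g,0}$ with $g\geq2$ is the open substack where $D$ consists of a smooth curve $C$ of genus $g$ and rational trees. Here $Z=M_g$ is the stack of smooth curves and $\Phi(h)=C$. We call $h|_C$ the \emph{handle} of $h$.
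\end{enumerate}
Let $z$ be a point of $Z$ with values in an algebraically closed field. \emph{Equivalence} of maps in the fiber $\cM_z$ is the equivalence relation generated by lying in the same connected component of $\cM_z$, and by $h\sim h+b$.

The following lemma is standard (compare \cite{GHS,dJS}). We write $\Def$ for deformation spaces. Contracting the teeth $c\colon D^+\to D$ satisfies $Rc_*\O_{D^+}=\O_D$, so each deformation of $h+A$ induces one of $(D,q)$.

\begin{lemma}
\label{good combs}
Let $h$ be a map over an algebraically closed field. There is a set $A$ of teeth, attached outside any given finite subset of $D$, such that:
\begin{enumerate}
\item[(i)] The morphism from $\Def(h+A)$ to the product of $\Def(D,q)$ with the completions of $X$ at the points $h(q_j)$ is smooth.
\item[(ii)] The map $h+A$ deforms, with the images of the marked points fixed, to maps $h'$ with smooth source and $H^1(h'^*T_X(-q))=0$.
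\end{enumerate}
\end{lemma}

\begin{proof}
Very free curves have $H^1(b^*T_X(-2))=0$. So the tangent vectors of embedded very free curves through a given point span the tangent space. Put $\shF=h^*T_X(-q)$. The space $H^0(D,\shF^\vee\otimes\omega_D)$ is finite-dimensional. Hence we can choose admissible points $z_i$ and embedded teeth $b_i$, with tangent vectors $v_i$, such that no non-zero section $s$ of $\shF^\vee\otimes\omega_D$ has $s(z_i)(v_i)=0$ for all $i$. We do this twice, with disjoint sets of points, so that the property persists when any one tooth is omitted.

Let $\Gamma\subset D\times X$ be the union of the graph of $h$ and the curves $B_i=\{z_i\}\times b_i(\PP^1)$. It is regularly embedded, with normal bundle $\shN$. A deformation of $h+A$ is the same as a deformation $\cD$ of $(D,q)$ together with a deformation of $\Gamma$ inside $\cD\times X$. If $\cD$ and the images of the marked points are prescribed, the obstructions lie in $H^1(\Gamma,\shN(-q))$.

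By the local computation in \cite[Lemma 2.6]{GHS}, the sheaf $\shN|_D$ consists of the rational sections of $h^*T_X$ with at most a simple pole at each $z_i$, in the direction $v_i$. A section of $\shN$ smooths the node $z_i$ to first order precisely if it has a pole there. Likewise, $\shN|_{B_i}$ contains the globally generated normal bundle of $B_i$ with finite colength, so $H^1(\shN|_{B_i}(-z_i))=0$. Thus restriction from $\shN(-q)$ to $\shN|_D(-q)$ is surjective on $H^0$ and bijective on $H^1$.

By Serre duality and the choice of teeth, $H^1$ vanishes for $\shN|_D(-q)$, and also for its subsheaf of sections without pole at a given $z_i$. The first vanishing gives (i). The second shows that each node $z_i$ can be smoothed, and the nodes of $D$ can be smoothed by (i). So the general deformation with fixed images of the marked points has smooth source. It is a graph with normal bundle $h'^*T_X$, and (ii) follows by semicontinuity.
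\end{proof}

We call such an $h+A$ a \emph{good comb}. By (i), the morphism $\Phi$ is smooth at good combs in each of the three cases. In case (c) this uses that contracting rational trees is a smooth morphism to $M_g$.

\begin{lemma}
\label{trees}
Attaching an arbitrary map of genus zero at a smooth unmarked point does not change the equivalence class.
\end{lemma}

\begin{proof}
Mark the attaching point on the map of genus zero and apply Lemma \ref{good combs}. After adding teeth, the map deforms to a free curve while the image of the marked point stays fixed. This free curve is a tooth, and can be removed.
\end{proof}

The next observation produces invariants of equivalence classes, and will be used twice.

\begin{lemma}
\label{invariants}
Let $\Xi$ be a set. Suppose we are given a relation ``$h$ is a limit of $\xi$'' between the maps $h$ in a fiber $\cM_z$ and the elements $\xi\in\Xi$, such that:
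\begin{enumerate}
\item[(i)] If $h$ is a limit of $\xi$, then so is $h+b$ for every tooth $b$.
\item[(ii)] There is an open substack $\cU\subset\cM_z$ containing the good combs, such that each $h\in\cU$ is a limit of exactly one $\xi$, which is locally constant in $h$.
\end{enumerate}
If $h$ and $h'$ are equivalent, and are limits of $\xi$ and $\xi'$, then $\xi=\xi'$.
\end{lemma}

\begin{proof}
Given $h$, some $h+A$ is a limit of some $\xi$, by Lemma \ref{good combs}. We claim that $\xi$ depends only on $h$. Suppose $h+A'$ is a limit of $\xi'$. If $A$ and $A'$ are attached at disjoint sets of points, a good comb on $h+A+A'$ is a limit of both elements, so $\xi=\xi'$. In general, compare both with a good comb on $h$ whose teeth avoid the attaching points of $A$ and $A'$.

Write $\gamma(h)=\xi$. Taking $A$ empty, we see that $\gamma(h)=\xi$ whenever $h$ is a limit of $\xi$. Taking $A$ away from the attaching point of $b$, we get $\gamma(h+b)=\gamma(h)$. Finally, let $h_t$ be a family of maps, and $h_{t_0}+A$ a good comb. The teeth extend over an \'etale neighborhood of $t_0$, and the maps $h_t+A_t$ lie in $\cU$ for $t$ near $t_0$. So $\gamma$ is locally constant. It is therefore constant on equivalence classes.
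\end{proof}

Now let $R\supset k$ be a strictly henselian discrete valuation ring with a morphism $\Spec(R)\to Z$. Its integral closure $V$ in an algebraic closure of the fraction field is a henselian valuation ring with algebraically closed residue field. Write $\bar\eta$ and $\bar s$ for the generic and the closed point of $\Spec(V)$. All maps in the next statement are understood to lie over the given morphism to $Z$.

\begin{proposition}
\label{generization}
In the above situation, the following holds:
\begin{enumerate}
\item[(i)] If two maps over $V$ have equivalent closed fibers, then they have equivalent generic fibers.
\item[(ii)] Every map over $\bar\eta$ is equivalent to the geometric generic fiber of a map over $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Xi$ be the set of equivalence classes in $\cM_{\bar\eta}$. Say that $h\in\cM_{\bar s}$ is a limit of $\xi$ if some map over $V$ has closed fiber $h$ and generic fiber in $\xi$. Condition (i) of Lemma \ref{invariants} holds because teeth extend.

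Let $\cM^\circ$ be the smooth locus of $\Phi$, and put $\cU=\cM^\circ_{\bar s}$. Given $h\in\cU$, choose an affine scheme $U$ and a smooth morphism $U\to\cM^\circ\times_Z\Spec(V)$ with $h$ in its image. Being smooth over $V$, the scheme $U$ is normal with finitely many irreducible components. So we may assume that it is irreducible. Then $U_{\bar\eta}$ is irreducible, and all its points belong to one class $\xi$. Since $V$ is henselian, each closed point $u\in U_{\bar s}$ lies on a section of $U$. For the same reason, each map over $V$ whose closed fiber is the image of $u$ lifts to a section of $U$. So the image of $u$ is a limit of $\xi$ and of no other class. This verifies condition (ii), and Lemma \ref{invariants} gives the first assertion.

For the second, extend the given map over $V$. The extension lies over the given morphism to $Z$, because $X^m$ and the stack $\overline M_g$ of stable curves are separated. After attaching teeth we may assume that its closed fiber $h$ lies in $\cM^\circ$. Choose a smooth chart $U\to\cM^\circ\times_Z\Spec(R)$ that has $h$ in its image and whose closed fiber is connected. The residue field of $R$ is separably closed, so this fiber is geometrically connected and has a rational point. The point lifts to a section over $R$. This gives a map over $R$ whose geometric closed fiber is equivalent to $h$, and we conclude with (i).
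\end{proof}

\section{Curves on separably rationally connected varieties}
\label{Curves}

We keep the notation of Section \ref{Combs}, and examine the cases (b), (c) and (a) in turn. The first step uses Koll\'ar's theorem that smooth projective separably rationally connected varieties have trivial \'etale fundamental group \cite[Corollaire 3.6]{Deb}.

\begin{proposition}
\label{genus zero}
Any two maps in $\cM_{0,m}$ over the same point of $X^m(k)$ are equivalent.
\end{proposition}

\begin{proof}
We first treat the geometric generic point $\bar\eta=\Spec(\Omega)$ of $Z=X^m$. The group $G=\Aut(\Omega/k(Z))$ acts on the set of equivalence classes in $\cM_{\bar\eta}$, with open stabilizers. Apply Proposition \ref{generization} (ii) to the strict henselizations $R\subset\Omega$ of the local rings of $Z$ in codimension one. It shows that all the corresponding inertia groups act trivially. These generate $G$ topologically, by purity and $\pi_1(Z)=1$. So $G$ acts trivially.

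Let $h_1,h_2$ be maps over $\bar\eta$. By Lemma \ref{good combs} we may assume that both are free curves. Join an unmarked point on $h_1$ to an unmarked point on $h_2$ by a third free curve. The resulting chain $h$ has $H^1(h^*T_X)=0$. Endowed with the marked points of $h_i$, it becomes a map $h_i'$ equivalent to $h_i$.

The open substack of $\cM_{0,0}$ where $H^1(h^*T_X)=0$ is smooth over the stack of nodal curves. So its connected component $\cN$ containing $h$ is irreducible, and the general member has smooth source. The preimage $\cN'\subset\cM_{0,m}$ is smooth over $\cN$ with irreducible generic fiber, hence irreducible. It contains $h_1'$ and $h_2'$, and $G$ permutes the irreducible components of $\cN'_{\bar\eta}$ transitively. Thus $h_2'\sim\sigma h_1'\sim h_1'$ for some $\sigma\in G$. So there is only one class over $\bar\eta$.

Now let $x=(x_j)\in X^m(k)$, and write $\bar\eta=(y_j)$. Choose morphisms $u_j\colon\PP^1_\Omega\to X$ with $u_j(0)=x_j$ and $u_j(\infty)=y_j$. From a map $h$ over $x$ we get a map $hu$ over $\bar\eta$, by gluing the point $0$ of $u_j$ to $q_j$ and marking $\infty$ instead. Reversing the roles of $0$ and $\infty$ gives an operation $h'\mapsto h'\bar u$ in the other direction, which preserves equivalence. By the above, all maps $hu\bar u$ are equivalent over $\Omega$.

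We check that $hu\bar u\sim h$. Glue the two copies of $u_j$ at a variable point $t\neq0$ rather than at $\infty$. This family extends to $t=0$ if we blow up the origin in both copies of the trivial family. In the limit, a chain of two contracted lines lies between $D$ and the $j$-th marked point, and each line carries a copy of $u_j$. We remove these copies by Lemma \ref{trees}. What remains is a degeneration of $h$, obtained from the constant family by blowing up twice on each marked section.

So any two maps over $x$ become equivalent over $\Omega$. Such an equivalence involves finitely many families and teeth. These spread out over a $k$-variety, and we specialize to a general $k$-point.
\end{proof}

\begin{proposition}
\label{locally constant}
The property that the handle is null-homotopic is constant on the geometric points of each connected component of $\cM_g^{\rm rt}$.
\end{proposition}

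\begin{proof}
We first check that two maps in the fiber over a fixed curve $C$ are equivalent if and only if their handles are homotopic. Consider a family of such maps $\cD\to X$ over a smooth connected curve $T$. The contraction $\cD\to C\times T$ is an isomorphism over an open set that meets all fibers, so the handles form a family of morphisms. Teeth do not change the handle. Hence equivalent maps have homotopic handles.

Conversely, let $\varphi\colon C\times T\dashrightarrow X$ be a family of morphisms. Over a dense open set of $T$ it is a family of stable maps. After a finite cover $T'\to T$ by a smooth connected curve, this extends to a family of stable maps over $T'$ with stabilized source $C\times T'$. Its handles are the $\varphi_t$. By Lemma \ref{trees} each map is equivalent to its handle, so the $\varphi_t$ are all equivalent.

Now take a map in $\cM_g^{\rm rt}$ over a strictly henselian discrete valuation ring. If the geometric generic handle is null-homotopic, so is the closed one, by Proposition \ref{specialization}. The converse follows from Proposition \ref{generization} (i), applied to the given map and a constant map on its stabilized source. Each point of an irreducible component is joined to the generic point by such a ring, and the assertion follows.
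\end{proof}

\begin{theorem}
\label{null-homotopic}
Let $X$ be a smooth projective separably rationally connected variety over an algebraically closed field, and $C$ a smooth connected projective curve of genus $g\geq2$. Then every morphism $f\colon C\to X$ is null-homotopic.
\end{theorem}

\begin{proof}
Replacing $X$ by $X\times\PP^3$, we may assume $\dim(X)\geq3$. We work in case (a), where the source may vary. Let $\Xi$ consist of the two properties ``the handle is null-homotopic'' and ``the handle is not null-homotopic''. Say that $h$ is a limit of $\xi$ if it is a specialization of a point of $\cM_g^{\rm rt}$ with property $\xi$. Condition (i) of Lemma \ref{invariants} holds because teeth extend. Let $\cU$ be the union of those connected components of the smooth locus of $\cM_{g,0}$ that meet $\cM_g^{\rm rt}$. It contains the good combs. Each of these components is irreducible, so it meets $\cM_g^{\rm rt}$ in a connected set, and Proposition \ref{locally constant} gives condition (ii). It therefore suffices to show that $f$ is equivalent, in the sense of case (a), to a constant map with smooth source.

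Let $\cN\subset\cM_{g,0}$ be the irreducible component through a good comb $f+A$. It dominates $\overline M_g$, by Lemma \ref{good combs} (i). Define its generic point over an algebraically closed field. In this field, choose a valuation ring whose center on the coarse space of $\overline M_g$ is a stable curve with only rational components. The generic map extends over this ring. So $\cN$ has a point, and then also a $k$-point $h$, whose source has only rational components. We have $f\sim h$.

Normalizing $g$ suitable nodes of $h$ gives a map in $\cM_{0,2g}$ over some point $(x_1,x_1,\ldots,x_g,x_g)$. We build a second map over this point. Take a morphism $w\colon\PP^1\to X$ and distinct points $z_j\neq0,\infty$ with $w(z_j)=x_j$; for this, apply Lemma \ref{good combs} to a marked tree through the $x_j$. At each $z_j$ attach a contracted line that carries the $j$-th pair of marked points. The two maps are equivalent by Proposition \ref{genus zero}. Gluing the pairs of marked points, we see that $h$ is equivalent to $w$ with a contracted nodal cubic attached at each $z_j$.

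Contracted curves can be moved along $w$. Attach them at the points $tz_j$ and let $t$ tend to $0$. After blowing up the origin, the limit is a contracted curve of genus $g$ with $w$ attached at one point. By Lemma \ref{trees} it is equivalent to a constant map, and we finish by smoothing its source.
\end{proof}

\section{Torsion on normal degenerations}
\label{Torsion}

From now on $k$ is algebraically closed of characteristic $p>0$. In this section $Y\subset\PP^N$ is a normal degeneration of a separably rationally connected variety, as defined in the introduction, and $\cX\subset\PP^N_R$ is a family exhibiting it as such. Then $Y$ is connected, hence integral. We assume $n=\dim(Y)\geq2$; otherwise $Y$ is a point or the projective line. A \emph{complete intersection curve} is a smooth connected curve of genus at least two that is the scheme-theoretic intersection of $Y$ with $n-1$ hypersurfaces. General hypersurfaces of large degrees give such curves.

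\begin{proposition}
\label{complete intersections}
Let $k\subset F$ be an algebraically closed extension and $C\subset Y_F$ a complete intersection curve. Then the inclusion $C\to Y_F$ is null-homotopic.
\end{proposition}

\begin{proof}
Enlarging $R$, we may assume that its residue field is $F$ \cite[$0_{\rm III}$, 10.3.1]{EGA}. Let $\tilde X\to\cX_{\bar\eta}$ be the given birational morphism, and $U\subset\cX_{\bar\eta}$ a dense open set over which it is an isomorphism.

The smooth curve $C$ is cut out by $n-1$ equations, so $Y_F$ is smooth along $C$ and the equations have independent differentials there. Hence any lifting of the equations to $R$ defines a smooth projective $R$-curve $\cC\subset\cX$. The liftings are Zariski dense in the space of all tuples of forms of the given degrees over $\bar\eta$. So we can arrange that $\cC_{\bar\eta}$ meets $U$. Its inclusion then factors over $\tilde X$, and is null-homotopic by Theorem \ref{null-homotopic}. Now apply Proposition \ref{specialization}.
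\end{proof}

A vector bundle is \emph{numerically flat} if both the bundle and its dual are nef. On a projective variety, these bundles are the representations of the \emph{S-fundamental group scheme} $\pi^S$. We need Langer's product formula $\pi^S(C\times T)=\pi^S(C)\times\pi^S(T)$ for complete varieties \cite{Lan}, and only in the case of smooth curves.

\begin{theorem}
\label{flat bundles}
Every numerically flat vector bundle $\shE$ on $Y$ is trivial.
\end{theorem}

\begin{proof}
We first check that triviality of $f^*\shE$ depends only on the homotopy class of $f\colon C\to Y$. Let $\varphi\colon C\times T\dashrightarrow Y$ be a family with $T$ projective, and resolve it by a sequence $W\to C\times T$ of blowing-ups of points. The pullback $\shE_W$ is numerically flat, hence trivial on every smooth rational curve. So it descends, one blowing-up at a time, to a numerically flat bundle $\shF$ on $C\times T$. The restriction of $\shF$ to $C\times\{t\}$ is $\varphi_t^*\shE$. If one of these is trivial, the product formula shows that $\shF$ comes from $T$, so all of them are trivial.

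By Proposition \ref{complete intersections}, the bundle $\shE$ is thus trivial on every complete intersection curve $C$. General hypersurface sections of normal varieties are normal. Applying the Lemma of Enriques--Severi--Zariski \cite[III.7.8]{Har} to successive sections of large degree, we find a $C$ for which $H^0(Y,\shE)\to H^0(C,\shE_C)$ is surjective. A trivialization on $C$ then extends to a homomorphism $\O_Y^{\oplus r}\to\shE$. The zero divisor of its determinant is disjoint from $C$, hence empty.
\end{proof}

\begin{corollary}
\label{no torsion}
We have $H^1(Y,\O_Y)=0$ and $\Pic^\tau_{Y/k}=0$. Every torsor over $Y$ under a finite $k$-group scheme is trivial.
\end{corollary}

\begin{proof}
An extension of $\O_Y$ by $\O_Y$ is numerically flat. So it is a trivial bundle, and splits. Numerically trivial invertible sheaves are also numerically flat. Thus $\Pic^\tau_{Y/k}$ has a single point and zero tangent space.

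Let $\pi\colon P\to Y$ be a torsor under a finite group scheme. The bundle $\pi_*\O_P$ becomes trivial on $P$, so it is numerically flat and hence trivial. This means $P=Y\times\Spec H^0(P,\O_P)$, which has a section over $Y$.
\end{proof}

In other words, the S-fundamental group scheme and Nori's fundamental group scheme of $Y$ are both trivial. We now turn to K\"ahler differentials.

\begin{theorem}
\label{differentials}
Every global section of $\Sym^m\Omega^1_Y$ with $m\geq1$ vanishes on the smooth locus. Moreover, $H^1(Y,\shL^{\otimes-1})=0$ for every ample invertible sheaf $\shL$.
\end{theorem}

\begin{proof}
Let $\theta$ be such a section and $\varphi\colon C\times T\dashrightarrow Y$ a family with $T$ projective. The image of $\varphi^*\theta$ in $\Sym^m\Omega^1_{C\times T/T}$ is defined outside a finite set. So it extends to an element of
$$
H^0(C\times T,\operatorname{pr}_1^*\omega_C^{\otimes m})=H^0(C,\omega_C^{\otimes m}).
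$$
Hence $\varphi_t^*\theta$ does not depend on $t$, and $\theta$ pulls back to zero on all complete intersection curves. Such curves pass through a general point in a general tangent direction. So $\theta$ is the zero function on the tangent bundle of the smooth locus.

We have $H^1(Y,\shL^{\otimes-p^e})=0$ for $e\gg0$, by Enriques--Severi--Zariski. It thus suffices to show, for each ample $\shL$, that Frobenius $H^1(Y,\shL^{\otimes-1})\to H^1(Y,\shL^{\otimes-p})$ is injective. Otherwise there is a non-zero map $\shL\to F_*\O_Y/\O_Y$. The target is torsion-free because $Y$ is normal, and $d\colon F_*\O_Y/\O_Y\to F_*\Omega_Y^1$ is generically injective. By adjunction we get a generically non-zero map $\shL^{\otimes p}\to\Omega^1_Y$. Its $m$-th symmetric power, applied to a non-zero section of $\shL^{\otimes pm}$, contradicts the first assertion.
\end{proof}

Note that one cannot use reflexive differentials here. The cone over a smooth plane cubic is a degeneration of smooth cubic surfaces, and its smooth locus carries a non-zero $1$-form.

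\section{The second cohomology group}
\label{Second}

A class in $H^2(Y,\O_Y)$ restricts to zero on every curve, so we now need families of curves. The aim of this section is:

\begin{theorem}
\label{second cohomology}
Let $Y$ be a degeneration of a separably rationally connected variety. If $Y$ satisfies $(R_2)$ and $(S_3)$, then $H^2(Y,\O_Y)=0$.
\end{theorem}

The proof requires some preparation. We may assume $n=\dim(Y)\geq2$. If $n\geq3$, the local rings at closed points have depth at least three, so $H^2(Y,\O_Y(-d))=0$ for $d\gg0$ \cite[XII, 1.4]{SGA2}. Hence $H^2(Y,\O_Y)$ injects into the corresponding group of a general hypersurface section of degree $d$. This section again satisfies $(R_2)$ and $(S_3)$, by Bertini's theorems \cite[\S3.4]{FOV}. Repeating the step, we find a smooth connected complete intersection surface $\Sigma\subset Y$ with
\begin{equation}
\label{restriction}
H^2(Y,\O_Y)\subset H^2(\Sigma,\O_\Sigma).
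\end{equation}

Choose $d$ so large that $H^1(\Sigma,\O_\Sigma(-d))=0$ and $\omega_\Sigma(d)$ is ample, and take a Lefschetz pencil of hypersurface sections of degree $d$ \cite[XVII, 2.5]{SGA7}. Its total space $\cC\subset\Sigma\times\PP^1$ is a family $\pi\colon\cC\to\PP^1$ of stable curves of genus $g\geq2$. A base point gives a section. So we have a decomposition
$$
R\pi_*\O_\cC=\O_{\PP^1}\oplus\shE[-1],\qquad\shE=R^1\pi_*\O_\cC,
$$
where $\shE$ is locally free, and this commutes with base change.

Let $F$ be an algebraic closure of $k(\PP^1)$, and $C=\cC_F$ the geometric generic fiber. By a \emph{cover} we mean the smooth projective model $S\to\PP^1$ of a finite extension of $k(\PP^1)$ inside $F$. It may be inseparable. Put
$$
H=\varinjlim_SH^2(\cC_S,\O)=\varinjlim_SH^1(S,\shE_S).
$$

\begin{lemma}
\label{survival}
The pullback map $H^2(\Sigma,\O_\Sigma)\to H$ is injective.
\end{lemma}

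\begin{proof}
The divisor $\cC_S\subset\Sigma\times S$ has ideal sheaf $\O_\Sigma(-d)\boxtimes\shN^{\otimes-1}$, where $\shN$ is ample on $S$. This sheaf has no $H^2$, by the K\"unneth formula and the vanishing of $H^0(S,\shN^{\otimes-1})$ and $H^1(\Sigma,\O_\Sigma(-d))$. So $H^2(\Sigma\times S,\O)$ injects into $H^2(\cC_S,\O)$, and it contains $H^2(\Sigma,\O_\Sigma)$.
\end{proof}

Fix $\alpha\in H^2(Y,\O_Y)$. A morphism $f\colon C\to Y_F$ comes from a rational map $\cC_S\dashrightarrow Y$, for some cover $S$. Choose a resolution of singularities $W\to\cC_S$ on which this map becomes a morphism. The singularities of $\cC_S$ have equations $xy=t^r$ and are rational, so $H^2(W,\O)=H^2(\cC_S,\O)$. The pullback of $\alpha$ to $W$ therefore defines an element
$$
\alpha(f)\in H,
$$
which does not depend on the choices. The following is the key step, and the one that uses positive characteristic.

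\begin{proposition}
\label{homotopy invariance}
The element $\alpha(f)$ depends only on the homotopy class of the morphism $f\colon C\to Y_F$.
\end{proposition}

\begin{proof}
Let $\varphi\colon C\times T\dashrightarrow Y_F$ be a family, where $T$ is a smooth connected projective curve over $F$, and let $t_0,t_1\in T(F)$. Write $e$ for the degree of the general $\varphi_t$. The stack
$$
M=\overline M_g(Y,e)\times_{\overline M_g}\PP^1
$$
parametrizes stable maps to $Y$ whose stabilized source is identified with a fiber of $\pi$. It is proper, so there is a surjection $N\to M$ from a projective $k$-scheme. Over $N$ we have a family of nodal curves $\cD$, a morphism $\cD\to Y$, and the stabilization $c\colon\cD\to\cC_N$. The latter satisfies $Rc_*\O_\cD=\O_{\cC_N}$, also after any base change. The pullback of $\alpha$ thus lies in
$$
H^2(\cD,\O)=H^2(\cC_N,\O)=H^2(N,\O_N)\oplus H^1(N,\shE_N).
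$$
Let $\sigma\in H^1(N,\shE_N)$ be its second component.

Write $N_F$ for the geometric generic fiber of $N\to\PP^1$. An $F$-point of $N_F$ extends to a morphism $\nu\colon S\to N$ from some cover. If $f$ is the handle of the corresponding stable map, then
\begin{equation}
\label{pullback}
\nu^*\sigma=\alpha(f)\quad\text{in }H.
\end{equation}
Indeed, the resolution $W\to\cC_S$ in the definition of $\alpha(f)$ can be chosen to factor over the component of $\cD_S$ that contains the handle.

The family $\varphi$ gives a morphism from a dense open set of $T$ to $M_F$. It lifts to a morphism $T'\to N_F$, for some finite surjection $T'\to T$ from a smooth connected projective curve. The handle at a point of $T'$ over $t\in T$ is $\varphi_t$. There is a further finite surjection $T''\to T'$ of such curves for which
\begin{equation}
\label{killing}
H^1(T',\O)\lra H^1(T'',\O)\quad\text{is zero.}
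\end{equation}
To see this, consider an Abel--Jacobi morphism $T'\to J$. It induces an isomorphism on $H^1(\O)$, and multiplication by $p$ on $J$ induces zero on $H^1(J,\O_J)$. Take for $T''$ the normalization of a reduced irreducible component of the pullback of $p\colon J\to J$ to $T'$.

Choose points $t_i''\in T''(F)$ over $t_i$. Take a cover $S$ such that the curve $T''$, these two points and the morphism to $N_F$ are defined over $k(S)$. By semistable reduction \cite{DM}, we may also assume that $T''$ has a regular projective semistable model over $S$. Blowing up closed points, we obtain a model $\rho\colon\cT\to S$ with a morphism $\cT\to N$ over $\PP^1$. Such blowing-ups do not change $R\rho_*\O$. So $\rho_*\O_\cT=\O_S$, and $R^1\rho_*\O_\cT$ is locally free. Consider the exact sequence
$$
0\lra H^1(S,\shE_S)\lra H^1(\cT,\shE_\cT)\lra H^0(S,\shE_S\otimes R^1\rho_*\O_\cT).
$$
At the geometric generic point, the image of $\sigma_\cT$ in the term on the right is an element of $\shE_F\otimes H^1(T'',\O)$ that comes from $T'$. It vanishes by \eqref{killing}. The sheaf is locally free, so the whole section vanishes, and $\sigma_\cT=\rho^*\sigma_0$ for some $\sigma_0\in H^1(S,\shE_S)$.

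The points $t_0''$ and $t_1''$ extend to sections of $\rho$, and both pull $\sigma_\cT$ back to $\sigma_0$. By \eqref{pullback} this gives $\alpha(\varphi_{t_0})=\sigma_0=\alpha(\varphi_{t_1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second cohomology}]
The scheme $Y$ is normal, and $C\subset Y_F$ is a complete intersection curve. By Proposition \ref{complete intersections}, the inclusion $\iota$ is homotopic to a constant morphism $f$. The corresponding map $\cC_S\to Y$ factors over the curve $S$, so $\alpha(f)=0$. Proposition \ref{homotopy invariance} gives $\alpha(\iota)=0$. But $\alpha(\iota)$ is the image of $\alpha|_\Sigma$ in $H$. Hence $\alpha=0$, by Lemma \ref{survival} and \eqref{restriction}.
\end{proof}

Note that the argument uses that all members of the pencil are nodal. To detect $H^3$ in the same way one would need a net of curves on a threefold. Such nets usually have cuspidal members, and base change then creates non-rational singularities.

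\section{Picard groups and Fano varieties}
\label{Fano}

We now apply the preceding results to smooth families. Let $R$ be a complete discrete valuation ring with residue field $k$ and fraction field $K$, and write $W=W(k)$ for the ring of Witt vectors.

\begin{theorem}
\label{picard constant}
Let $\cX$ be a smooth projective $R$-scheme whose geometric generic fiber is separably rationally connected, and let $Y$ be its closed fiber. Then the restriction maps
$$
\Pic(\cX_{\bar K})\longleftarrow\Pic(\cX)\lra\Pic(Y)
$$
are bijective, and these groups are free of finite rank. Moreover, $H^1_{\rm dR}(Y/k)=0$, and $H^2_{\rm crys}(Y/W)$ is torsion-free.
\end{theorem}

\begin{proof}
We have $H^1(Y,\O_Y)=H^2(Y,\O_Y)=0$. So invertible sheaves on $Y$ lift uniquely to all infinitesimal neighborhoods, and then to $\cX$ by Grothendieck's Existence Theorem. The same holds over the integral closure $R'$ of $R$ in any finite extension $K'$. The scheme $\cX_{R'}$ is regular and its closed fiber is an integral principal divisor, hence $\Pic(\cX_{R'})=\Pic(\cX_{K'})$. Passing to the limit gives the bijections. The group $\Pic(Y)$ is free of finite rank because $\Pic^\tau_{Y/k}=0$.

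By Theorem \ref{differentials} we also have $H^0(Y,\Omega^1_Y)=0$, so $H^1_{\rm dR}(Y/k)=0$. This group surjects onto the $p$-torsion of $H^2_{\rm crys}(Y/W)$, by the universal coefficient sequence.
\end{proof}

In particular, the index is constant in smooth families of Fano varieties with separably rationally connected generic fiber. This question was raised by Gounelas and Javanpeykar \cite{GJ}. In mixed characteristic they reduced it to the integral Hodge conjecture for one-cycles, so in that case the constancy of the index also follows from \cite{HW}.

In characteristic zero, klt Fano varieties are rationally connected, by \cite{Cam,KMM} in the smooth case and \cite{Zha} in general. Their resolutions of singularities are thus separably rationally connected. So Corollary \ref{no torsion} gives $\Pic^\tau_{Y/k}=\Upsilon_{Y/k}=0$ for every normal reduction $Y$ of a klt Fano variety. For smooth reductions we can say more:

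\begin{theorem}
\label{fano}
Let $Y$ be a smooth Fano variety over $k$ that is the closed fiber of a flat proper scheme over a discrete valuation ring of characteristic zero. Then
$$
\Pic^\tau_{Y/k}=\Upsilon_{Y/k}=0\quad\text{and}\quad H^0(Y,\Omega^1_Y)=H^1(Y,\O_Y)=H^2(Y,\O_Y)=0.
$$
If $\dim(Y)\leq5$, then $H^i(Y,\O_Y)=0$ for all $i>0$.
\end{theorem}

\begin{proof}
The lifting is smooth and its anticanonical sheaf is ample. So it is projective, and its geometric generic fiber is a smooth Fano variety in characteristic zero. The displayed vanishing now follows from Corollary \ref{no torsion} and Theorems \ref{differentials} and \ref{second cohomology}.

Let $n=\dim(Y)\geq2$. We have $H^0(Y,\omega_Y)=0$, and Theorem \ref{differentials} gives $H^1(Y,\omega_Y)=0$. By Serre duality, $H^i(Y,\O_Y)$ vanishes for $i=n-1$ and $i=n$. For $n\leq5$ this leaves only the case $n=5$ and $i=3$, which follows from $\chi(\O_Y)=1$.
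\end{proof}

\begin{corollary}
\label{non-liftable}
Let $Y$ be a smooth Fano variety over $k$ for which one of $\Pic^\tau_{Y/k}$, $H^0(Y,\Omega_Y^1)$ or $H^2(Y,\O_Y)$ is non-zero. Then $p$ is nilpotent in the versal deformation ring of $Y$ over $W$. Furthermore, no flat proper deformation of $Y$ over a discrete valuation ring has separably rationally connected geometric generic fiber.
\end{corollary}

\begin{proof}
The versal formal deformation is algebraizable, because $\omega_Y^{\otimes-1}$ is ample and lifts. If $p$ is not nilpotent in its base ring, this ring has a one-dimensional integral quotient in which $p\neq0$. The normalization of the quotient is a discrete valuation ring of characteristic zero with residue field $k$, in contradiction to Theorem \ref{fano}. The last assertion follows from Corollary \ref{no torsion} and Theorems \ref{differentials} and \ref{second cohomology}, since such deformations are projective.
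\end{proof}

This applies to the fourfold of Waldron and Witaszek \cite{WW}, and to every smooth Fano variety with unusual torsion in the sense of \cite{FS}.

\end{document}
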